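\documentclass[oneside, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rd}{\operatorname{rd}}

\title[Sharp conditions for time-translation symmetry breaking]{Sharp conditions for the absence of time-translation symmetry breaking in interacting particle systems}
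\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study interacting particle systems on $\Z^d$ with bounded update size and interaction strength $O(\abs{x-y}^{-\alpha})$. We prove that the long-time limit points of all such systems are stationary if and only if $d=1$ and $\alpha\geq3$. If the non-zero rates are bounded from below, then $d=1$ and $\alpha\geq2$ suffice. Thus a conjecture of Jahnel and K\"oppl, which puts the threshold at $2$, holds for such rates and fails in general. The counterexamples include a nearest-neighbour system on $\Z^2$ with a time-periodic law.
\end{abstract}
\maketitle

\section{Introduction}
We study Markov processes on $\Omega=\{0,\dots,q-1\}^{\Z^d}$ whose generator acts on local functions by
\begin{align*}
\mathscr{L}f(\eta)=\sum_{\Delta\Subset\Z^d}\sum_{\xi_\Delta}c_\Delta(\eta,\xi_\Delta)\left[f(\xi_\Delta\eta_{\Delta^c})-f(\eta)\right].
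\end{align*}
Here $\Delta$ runs over finite sets, and $c_\Delta(\eta,\xi_\Delta)$ is the rate at which the spins in $\Delta$ are replaced by $\xi_\Delta$. An example to keep in mind is the Glauber dynamics of an Ising model with couplings of order $\abs{x-y}^{-\alpha}$, or a non-reversible modification of it.

A finite continuous-time Markov chain always converges in law, whereas the law of an infinite system may oscillate forever. Mountford \cite{Mou95} and Ram\'irez--Varadhan \cite{RV96} ruled this out for finite-range systems on $\Z$, by showing that all limit points are stationary. Jahnel and K\"oppl \cite[Theorem~2.5]{JK26} extended this to exponentially decaying interactions, which is the most general result of its kind that we know. Their paper leads to three questions.
\begin{enumerate}[\bfseries (Q1)]
\item \textbf{Power laws:} Does the theorem survive on $\Z$ if the interactions decay only like $\abs{x-y}^{-\alpha}$?
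\item \textbf{The threshold:} Does it hold for all $\alpha>2$, as conjectured in \cite[Section~7]{JK26}?
\item \textbf{Two dimensions:} Does it hold for short-range systems on $\Z^2$? This is expected in \cite{JK26}, in line with non-rigorous arguments such as \cite{GMSB93}.
\end{enumerate}

We answer all three within the class of systems considered in \cite{JK26}. The theorem holds for $\alpha\geq3$, and for $\alpha\geq2$ if the non-zero rates are bounded from below. Without such a lower bound it fails for every $\alpha<3$. On $\Z^2$ it fails already for nearest-neighbour interactions.

Time-periodic particle systems were constructed in \cite{JK14} for $d\geq3$ and in \cite{JK25a} for $d=1,2$. These examples have infinite range, and the latter come from XY models with exponent $\alpha\in(d,2d)$. For reversible short-range systems in $d=1,2$, periodic behaviour is excluded in \cite{JK25b}. Linear spreading of information for random-range interactions with $\alpha>2d+1$ is announced in \cite{JK26}.

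Our proofs borrow several ideas. The time-dependent speed-up is from \cite{RV96} and is also used in \cite{JK26}. Controlling the entropy in a box by its increments in larger boxes goes back to Holley and Stroock \cite{HS77}. Solving a hierarchy of entropy inequalities with an auxiliary jump process is a technique from propagation of chaos \cite{Lac23,LYZ24}. The counterexamples average measured clock offsets, as network time protocols do. They also use the binary hierarchies of long edges from long-range percolation \cite{Bis04,CD16}, the digit-by-digit reconstruction from phase estimation \cite{Kit95}, and standard devices from computing: Hamming and Gray codes, double buffering, and a token ring as in \cite{Her90}.

\subsection*{Organisation of the manuscript}
Section~\ref{sec:results} contains the setting and the results, and Section~\ref{sec:strategy} sketches the arguments. The positive results are proved in Section~\ref{sec:attractor}. Section~\ref{sec:relay} gives a criterion for periodic orbits, which we apply on $\Z$ in Section~\ref{sec:one} and on $\Z^2$ in Section~\ref{sec:two}. Section~\ref{sec:outlook} lists what remains open.

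\section{Setting and main results}\label{sec:results}
\subsection{Interacting particle systems}
Let $\delta_y(f)$ be the largest change of $f$ caused by changing the spin at $y$. For $x\neq y$ put
\begin{align*}
\gamma(x,y)=\sum_{\Delta\ni x}\sum_{\xi_\Delta}\delta_y\big(c_\Delta(\cdot,\xi_\Delta)\big).
\end{align*}
All systems in this paper have continuous rates and satisfy the following conditions, named as in \cite{JK26}.
\begin{enumerate}
\item[\textbf{(L1)}] $\mathbf{C}_1:=\sup_x\sum_{\Delta\ni x}\sum_{\xi_\Delta}\norm{c_\Delta(\cdot,\xi_\Delta)}_\infty<\infty$.
\item[\textbf{(L2)}] $\sup_x\sum_{y\neq x}\gamma(x,y)<\infty$.
\item[\textbf{(R1)}] There is an integer $L\geq1$ such that $c_\Delta\equiv0$ whenever $\operatorname{diam}(\Delta)\geq L$.
\end{enumerate}
By \cite[Theorem~I.3.9]{Lig05}, $\mathscr{L}$ then generates a Feller semigroup $(S(t))_{t\geq0}$. Translation invariance is not assumed. We will refer to two further conditions.
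\begin{enumerate}
\item[\textbf{(D$_\alpha$)}] There is a constant $C$ with $\gamma(x,y)\leq C\abs{x-y}^{-\alpha}$ for all $x\neq y$.
\item[\textbf{(LB)}] There is $c_0>0$ such that every value $c_\Delta(\eta,\xi_\Delta)$ is either $0$ or at least $c_0$.
\end{enumerate}
Write $\mathscr{S}$ for the set of stationary measures, $\mathscr{O}$ for the set of $\nu$ with $\nu S(t)=\nu$ for some $t>0$, and $\mathscr{A}$ for the set of weak limit points of trajectories $\mu S(t)$ as $t\to\infty$. Then $\mathscr{S}\subset\mathscr{O}\subset\mathscr{A}$. Time-translation symmetry is \emph{weakly broken} if $\mathscr{A}\neq\mathscr{S}$ and \emph{strongly broken} if $\mathscr{O}\neq\mathscr{S}$. Finally, $d_{{\rm TV},\Lambda}$ is the $\ell^1$-distance between marginals on $\Lambda$.

\subsection{Absence of time-translation symmetry breaking in one dimension}
The relevant quantity is the variation of the square roots of the rates. With $\Delta^r=\{y\colon\dist(y,\Delta)\leq r\}$, let
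\begin{align*}
\omega(r)=\sup_{\Delta,\xi_\Delta}\sup\Big\{\big|\sqrt{c_\Delta(\eta,\xi_\Delta)}-\sqrt{c_\Delta(\eta',\xi_\Delta)}\big|\colon \eta=\eta'\text{ on }\Delta^r\Big\}.
\end{align*}

\begin{theorem}[Quantitative attractor property]\label{thm:quant}
Let $d=1$ and $\omega(r)=O(r^{-\kappa})$ for some $\kappa\geq1$. There are constants $C,t_0$ such that for all initial laws $\mu$ and all $\tau>0$, $t\geq t_0$ and $1\leq n\leq\log t$,
\begin{align*}
d_{{\rm TV},[-n,n]}\big(\mu S(t),\mu S(t+\tau)\big)\leq C(1+\tau)\cdot
\begin{cases}(\log t)^{-1/2}&\text{if }\kappa>1,\\(\log\log t)^{-1/2}&\text{if }\kappa=1.\end{cases}
\end{align*}
In particular, $\mathscr{A}=\mathscr{O}=\mathscr{S}$, and the system is ergodic if $\abs{\mathscr{S}}=1$.
\end{theorem}

Under the hypotheses of \cite[Theorem~2.5]{JK26}, $\omega$ decays exponentially, so that theorem is a special case. For power laws we obtain the following.

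\begin{theorem}[Absence of time-translation symmetry breaking]\label{thm:main}
Let $d=1$ and assume $\mathbf{(D_\alpha)}$. Then $\mathscr{A}=\mathscr{O}=\mathscr{S}$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\alpha\geq3$;
\item $\alpha\geq2$ and $\mathbf{(LB)}$ holds.
\end{enumerate}
\end{theorem}

Part (b) proves the conjecture of \cite{JK26} under $\mathbf{(LB)}$ and adds the endpoint. It covers, for example, Glauber dynamics with inverse-square couplings at any positive temperature. The periodic systems of \cite{JK25a}, which are the counterexamples quoted in \cite{JK26} for $1<\alpha<2$, satisfy $\mathbf{(LB)}$.

\subsection{Time-periodic behaviour in one and two dimensions}
We say that single-site rates are \emph{strictly positive} if every spin jumps to every other value at a positive rate in every configuration. Such a system is locally irreducible, which is the non-degeneracy asked for in \cite{JK25a}.

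\begin{theorem}[Periodic orbits on $\Z$]\label{thm:one}
For every $\alpha<3$ there are a system on $\Z$ with single-site updates satisfying $\mathbf{(D_\alpha)}$ and a law $\nu$ such that $t\mapsto\nu S(t)$ is periodic with minimal period $1$. The rates can be chosen translation invariant or, alternatively, strictly positive.
\end{theorem}

\begin{theorem}[Periodic orbits with finite range]\label{thm:two}
For every $d\geq2$ there are a system on $\Z^d$ with single-site updates and nearest-neighbour interactions and a law $\nu$ such that $t\mapsto\nu S(t)$ is periodic with minimal period $1$. The rates can be chosen translation invariant or, alternatively, strictly positive.
\end{theorem}

In the translation-invariant versions part of each spin is frozen, and $\nu$ is not translation invariant. In the strictly positive versions the rates are not bounded away from zero. Combining the last three theorems gives a classification.

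\begin{corollary}[Sharp threshold]
Let $d\geq1$ and $\alpha>d$. All systems on $\Z^d$ satisfying $\mathbf{(D_\alpha)}$ have $\mathscr{A}=\mathscr{S}$ if and only if $d=1$ and $\alpha\geq3$. The same is true with $\mathscr{O}$ in place of $\mathscr{A}$.
\end{corollary}

\section{Proof strategy}\label{sec:strategy}
This section is informal. In \cite{JK26} the dynamics is first restricted to a finite volume and then sped up. The restriction error carries a factor $\e^{Ct}$, which a power law cannot absorb. We do not restrict the dynamics. Instead we follow the squared Hellinger distances $H_n$ between the original and the sped-up process on all boxes $[-n,n]$ at once. The effect of the exterior on $H_n$ is bounded by \emph{increments} $H_{n+2^j}-H_n$, with weights $2^{(1-2\kappa)j}$. This bound is the generator of an increasing random walk, so no exponential factor appears. In time $u$ the walk moves by order $u$ if $\kappa>1$ and by order $u\log u$ if $\kappa=1$. Both functions have a non-integrable reciprocal, which is what the speed-up argument needs.

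The counterexamples rest on the fact that the average of $N$ Poisson clocks stays accurate for a time of order $N$. This is useful if the average can be read off in much less time. On $\Z^2$, information crosses $N$ sites in time $\sqrt N$. On $\Z$ with $2<\alpha<3$, it does so in time about $N^{\alpha-2}$. We build a sequence of increasingly accurate clocks and let each one be corrected by the next. A single reading is very noisy, but there is time to average many of them. The corrected phases converge to an eigenfunction of the semigroup with eigenvalue $\e^{2\pi it}$.

\section{The strong attractor property}\label{sec:attractor}
Assume the hypotheses of Theorem~\ref{thm:quant} and put $\Lambda_n=[-n,n]\cap\Z$. The asserted inequality is preserved under weak limits of $\mu$, so we may assume that $\mu$ charges every cylinder. Fix $t>0$ and a continuous function $\lambda\colon[0,t]\to[1,\infty)$, and set
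\begin{align*}
\mu_s=\mu S(s),\qquad\nu_s=\mu S\Big(\int_0^s\lambda(u)\dd u\Big),\qquad
H_n(s)=\sum_{\sigma}\big(\sqrt{\mu_s(\sigma)}-\sqrt{\nu_s(\sigma)}\big)^2,
\end{align*}
where $\sigma$ runs over the configurations on $\Lambda_n$. Since $\frac{\dd}{\dd s}\mu_s(\sigma)\geq-\mathbf{C}_1\abs{\Lambda_n}\mu_s(\sigma)$, all cylinder probabilities stay positive. Hence $H_n$ is continuously differentiable. Moreover, $H_n(0)=0$ and $0\leq H_n\leq2$.

\begin{lemma}[Conditional rates]\label{lem:cond}
Let $P,Q$ be probability measures concentrated on the same cylinder over $\Lambda_n$. Put $\Lambda^{(0)}=\Lambda_n$ and $\Lambda^{(j)}=\Lambda_{n+2^j}$ for $j\geq1$. Let $h_j$ be the $\ell^2$-distance between the square roots of the marginals of $P$ and $Q$ on $\Lambda^{(j)}$. Let $g\geq0$ be continuous, with $\abs{g(\eta)-g(\eta')}\leq o_j$ whenever $\eta=\eta'$ on $\Lambda^{(j-1)}$. Then
\begin{align*}
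\big|\sqrt{P(g^2)}-\sqrt{Q(g^2)}\big|\leq2\sum_{j\geq1}o_jh_j.
\end{align*}
\end{lemma}

\begin{proof}
Let $g_j(\eta)=\inf\{g(\eta')\colon\eta'=\eta\text{ on }\Lambda^{(j)}\}$. Then $g_j\uparrow g$, the function $g_0$ is constant on the cylinder, and $0\leq g_j^2-g_{j-1}^2\leq2o_jg_j$. If $P_j,Q_j$ are the marginals on $\Lambda^{(j)}$, the Cauchy--Schwarz inequality gives
\begin{align*}
\big|(P-Q)(g_j^2-g_{j-1}^2)\big|&\leq2o_j\sum\big|\sqrt{P_j}-\sqrt{Q_j}\big|\big(\sqrt{P_j}+\sqrt{Q_j}\big)g_j\\
&\leq2o_jh_j\big(\sqrt{P(g^2)}+\sqrt{Q(g^2)}\big).
\end{align*}
Sum over $j$ and divide by the last factor. If that factor vanishes, the claim is trivial.
\end{proof}

\begin{proposition}[Hellinger hierarchy]\label{prop:hier}
There is a constant $\mathbf{C}$, depending only on the rates, such that for all $n\geq1$
\begin{align*}
H_n'(s)\leq\mathbf{C}\sum_{j\geq1}2^{(1-2\kappa)j}\big(H_{n+2^j}(s)-H_n(s)\big)+\mathbf{C}n\big(\lambda(s)-1\big)^2.
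\end{align*}
\end{proposition}

\begin{proof}
Fix $s$ and write $w(\sigma)=\sqrt{\mu_s(\sigma)\nu_s(\sigma)}$ and $v(\sigma)=\sqrt{\nu_s(\sigma)/\mu_s(\sigma)}$. Then $H_n=2-2\sum_\sigma w(\sigma)$ and
\begin{align*}
H_n'=-\sum_\sigma\big(\mu_s'(\sigma)v(\sigma)+\nu_s'(\sigma)/v(\sigma)\big).
\end{align*}
Consider an update $e=(\Delta,\xi_\Delta)$ with $\operatorname{diam}(\Delta)<L$ and $\Delta\cap\Lambda_n\neq\emptyset$. It turns $\sigma$ into a configuration $\sigma^e$ on $\Lambda_n$. Let $a$ and $b$ be the conditional expectations of $c_\Delta(\cdot,\xi_\Delta)$ given $\sigma$ under $\mu_s$ and $\nu_s$. The probability fluxes from $\sigma$ to $\sigma^e$ are $\mu_s(\sigma)a$ and $\nu_s(\sigma)\lambda b$. With $z=v(\sigma^e)/v(\sigma)$, the pair $(\sigma,e)$ therefore contributes to $H_n'$ the amount
\begin{align*}
w(\sigma)\big(a+\lambda b-az-\lambda b/z\big)&\leq w(\sigma)\big(\sqrt a-\sqrt{\lambda b}\big)^2\\
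&\leq2w(\sigma)\big(\sqrt a-\sqrt b\big)^2+2w(\sigma)b(\lambda-1)^2.
\end{align*}
By $\mathbf{(L1)}$ and $\sum_\sigma w(\sigma)\leq1$, the last terms add up to at most $2\mathbf{C}_1\abs{\Lambda_n}(\lambda-1)^2$.

For the other terms let $r=\dist(\Delta,\Lambda_n^c)\geq0$. The number of updates with a given $r$ is bounded in terms of $q$ and $L$. If $m\geq0$ and $r+m\geq L$, then $\Delta^{r+m-L}\subset\Lambda_{n+m}$. Hence Lemma~\ref{lem:cond} applies to $\mu_s(\cdot|\sigma)$, $\nu_s(\cdot|\sigma)$ and $g=\sqrt{c_\Delta(\cdot,\xi_\Delta)}$ with $o_j=C(r+2^j)^{-\kappa}$. For $i\leq j$ we have
\begin{align*}
\sum_{r\geq0}(r+2^i)^{-\kappa}(r+2^j)^{-\kappa}&\leq2^{(3/4-\kappa)i}\sum_{r\geq0}(r+1)^{-3/4}(r+2^j)^{-\kappa}\\
&\leq C2^{(1/2-\kappa)(i+j)}2^{-(j-i)/4}.
\end{align*}
The matrix $(2^{-\abs{i-j}/4})_{i,j}$ is bounded on $\ell^2$, so
\begin{align*}
\sum_e\big(\sqrt a-\sqrt b\big)^2\leq C\sum_{r\geq0}\Big(\sum_{j\geq1}(r+2^j)^{-\kappa}h_j(\sigma)\Big)^2\leq C\sum_{j\geq1}2^{(1-2\kappa)j}h_j(\sigma)^2.
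\end{align*}
Expanding the square in the definition of $h_j(\sigma)^2$ shows that $\sum_\sigma w(\sigma)h_j(\sigma)^2=H_{n+2^j}-H_n$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $(Z_u)_{u\geq0}$ start at $n$ and jump by $+2^j$ at rate $\mathbf{C}2^{(1-2\kappa)j}$, $j\geq1$. Put $u_0=\log t\geq3$, and let $\zeta$ be the first time $u$ at which $Z$ makes a jump larger than $(u+u_0)^2$. Such jumps occur at rate at most $C(u+u_0)^{-2}$, so $\mathbb{P}(\zeta<\infty)\leq C/u_0$. Summing the means of the smaller jumps gives
\begin{align*}
\E\big[Z_u\mathbf{1}_{u<\zeta}\big]\leq CV(u),\qquad V(u):=\begin{cases}u+u_0&\text{if }\kappa>1,\\(u+u_0)\log(u+u_0)&\text{if }\kappa=1.\end{cases}
\end{align*}
Integrate $u\mapsto H_{Z_u}(t-u)$ along the path up to time $\zeta\wedge t$, using Proposition~\ref{prop:hier} between jumps. As $H$ is bounded and the total jump rate is finite, the jump increments cancel in expectation against the first term of the hierarchy. Since $H_m(0)=0$ for all $m$, we get
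\begin{align*}
H_n(t)\leq2\mathbb{P}(\zeta\leq t)+C\int_0^tV(u)\big(\lambda(t-u)-1\big)^2\dd u.
\end{align*}
Let $I=\int_0^tV(u)^{-1}\dd u$ and choose $\lambda(t-u)=1+\tau/(IV(u))$. Then $\nu_t=\mu S(t+\tau)$ and
\begin{align*}
H_n(t)\leq C/\log t+C\tau^2/I.
\end{align*}
For large $t$ we have $I\geq\frac12\log t$ if $\kappa>1$, and $I\geq\frac12\log\log t$ if $\kappa=1$. The estimate follows because $d_{{\rm TV},\Lambda_n}(\mu_t,\nu_t)\leq2\sqrt{H_n(t)}$.

If $\mu S(t_i)\to\nu$ with $t_i\to\infty$, then $\mu S(t_i+\tau)\to\nu S(\tau)$ by the Feller property, so $\nu S(\tau)=\nu$. The statement on ergodicity follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\eta'$ on $\Delta^r$, and let $c,c'$ be the values of $c_\Delta(\cdot,\xi_\Delta)$ at $\eta,\eta'$. For any $x\in\Delta$, continuity gives
\begin{align*}
\abs{c-c'}\leq\sum_{\abs{y-x}>r}\gamma(x,y)\leq C(1+r)^{1-\alpha}.
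\end{align*}
In general $|\sqrt c-\sqrt{c'}|\leq\abs{c-c'}^{1/2}$, so Theorem~\ref{thm:quant} applies with $\kappa=(\alpha-1)/2$. Under $\mathbf{(LB)}$ we have $|\sqrt c-\sqrt{c'}|\leq\abs{c-c'}/\sqrt{c_0}$, so it applies with $\kappa=\alpha-1$.
\end{proof}

\section{From approximate clocks to periodic orbits}\label{sec:relay}
Both examples consist of finite parts, called \emph{stage $k$} and \emph{bridge $k$}, for $k\geq k_0$ with $k_0$ large. Bridge $k$ lies between stages $k$ and $k+1$. All other spins are frozen. We put
\begin{align*}
M=M_k=2^{k^2},\qquad\text{so that }M_{k+1}=M^{1+o(1)}.
\end{align*}
A quantity is \emph{negligible} if it is $O(M^{-N})$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. This notion is stable under $M^{O(1)}$ intersections.

Stage $k$ carries a real-valued clock $\theta_k(t)$. Bridge $k$ stores a correction $u_k\in M^{-1}\Z/\Z$, and it receives a delayed copy $\hat u_{k+1}$ of $u_{k+1}$ through stage $k+1$. It takes noisy \emph{samples} of $\theta_{k+1}-\theta_k$ modulo an integer $p_k$, in consecutive \emph{batches} of $n_k$ samples. At the end of a batch, it lifts the samples to real numbers within $p_k/2$ of a representative of the first one and sets
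\begin{align}\label{eq:update}
u_k\leftarrow\hat u_{k+1}+\text{(average of the lifted samples)}\pmod1,
\end{align}
rounded down to a multiple of $M^{-1}$. If the samples have real representatives forming a set of diameter less than $p_k/2$, then the average in \eqref{eq:update} equals the average of these representatives modulo $1$.

In both examples, the parts with index at least $k$ evolve autonomously. If $U_k$ is the set of sites they occupy, then $U_k\downarrow\emptyset$. We write $\norm{\cdot}_{\mathbb{T}}$ for the distance to the nearest integer.

\begin{proposition}[Relay of clocks]\label{prop:relay}
Let $R_k\geq4^k$, $\tau_k\geq2^k$ and $b_k\in\R$ be constants with $\tau_k/\tau_{k+1}\leq2^{-k}$. Suppose that the following hold for each $k$ and each initial configuration, possibly after restarting the process at an almost surely finite stopping time.
\begin{enumerate}[\bfseries (B1)]
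\item $R_k(\theta_k(t)-\theta_k(0))$ is a Poisson process of rate $R_k$. The quantities $\theta_k\bmod1$ and $u_k$ are fixed functions of the states of stage $k$ and bridge $k$.
\item For every $s>0$, the expected number of batches that bridge $k$ completes during $[t-s,t]$ tends to $s/\tau_k$ as $t\to\infty$.
\item For all large $t$, with probability at least $1-2^{-k}$, there is $t'\in[t-4\tau_k,t]$ with
\begin{align*}
\norm{u_k(t)-u_{k+1}(t')-\theta_{k+1}(t)+\theta_k(t)-b_k}_{\mathbb{T}}\leq2^{-k}.
\end{align*}
\end{enumerate}
Then the system has an orbit with minimal period $1$. This remains true if each site $x$ is additionally set to each value at a sufficiently small rate $\varepsilon_x>0$.
\end{proposition}

\begin{proof}
Consider the local functions $\Phi_k=\exp\big(2\pi i(\theta_k+u_k+\sum_{k_0\leq j<k}b_j)\big)$ and the continuous functions
\begin{align*}
f_k=\abs{\Phi_{k+1}-\Phi_k}+\int_0^1\big|S(s)\Phi_k-\e^{2\pi is}\Phi_k\big|\dd s.
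\end{align*}
By $\mathbf{(B2)}$, the probability that $u_{k+1}$ changes during $[t-4\tau_k,t]$ is at most $4\cdot2^{-k}+o(1)$ as $t\to\infty$. Together with $\mathbf{(B3)}$, this bounds $\E|\Phi_{k+1}(\eta_t)-\Phi_k(\eta_t)|$ by $C2^{-k}+o(1)$. For $s\leq1$, $\mathbf{(B1)}$ and $\mathbf{(B2)}$ give
\begin{align*}
\E\big|\Phi_k(\eta_{t+s})-\e^{2\pi is}\Phi_k(\eta_t)\big|\leq2\pi R_k^{-1/2}+2/\tau_k+o(1).
\end{align*}
Thus $\limsup_{t\to\infty}S(t)f_k(\eta)\leq C2^{-k}$ for every $\eta$. By the strong Markov property and Fatou's lemma, the initial stopping time does not affect this conclusion. By Fatou's lemma again,
\begin{align}\label{eq:fk}
\mu(f_k)\leq C2^{-k}\qquad\text{for all }\mu\in\mathscr{S}\text{ and all }k.
\end{align}

Fix $\mu\in\mathscr{S}$, which exists by compactness. By \eqref{eq:fk}, $\Phi_k$ converges in $L^1(\mu)$ to some $\Phi$ with $\abs{\Phi}=1$, and $S(s)\Phi=\e^{2\pi is}\Phi$ in $L^1(\mu)$ for almost every $s\in[0,1]$. The semigroup property extends this to all $s>0$. Since $\abs{\Phi}=1$, the stationary process satisfies $\Phi(\eta_s)=\e^{2\pi is}\Phi(\eta_0)$ almost surely. In particular, $\mu(\Phi)=\mu(\Phi^2)=0$. So $\nu=(1+\operatorname{Re}\Phi)\mu$ is a probability measure, and
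\begin{align*}
\nu S(s)=\big(1+\operatorname{Re}(\e^{-2\pi is}\Phi)\big)\mu,\qquad(\nu S(s))(\Phi)=\tfrac12\e^{2\pi is}.
\end{align*}
This orbit has minimal period $1$.

It remains to add the noise. By \eqref{eq:fk} there are $t_k\geq1$ with
\begin{align*}
\frac1{t_k}\int_0^{t_k}S(t)f_k\,\dd t\leq(C+1)2^{-k}\qquad\text{on }\Omega.
\end{align*}
Otherwise a limit point of time-averaged laws would be a stationary measure violating \eqref{eq:fk}. Each site belongs to only finitely many $U_k$, so we can choose summable $\varepsilon_x>0$ with $\sum_{x\in U_k}\varepsilon_x\leq2^{-k}/t_k$ for all $k$. Let $S^\varepsilon$ be the perturbed semigroup. For $f\in\{f_k,\Phi_k\}$, the function $S(t)f$ depends only on the spins in $U_k$. Duhamel's formula therefore gives
\begin{align*}
\norm{S^\varepsilon(t)f-S(t)f}_\infty\leq2q\norm{f}_\infty2^{-k}\qquad\text{for }t\leq t_k.
\end{align*}
Consequently \eqref{eq:fk} holds, with a larger constant, for the stationary measures of $S^\varepsilon$ and with $S^\varepsilon$ in the definition of $f_k$. The previous paragraph then applies to $S^\varepsilon$.
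\end{proof}

The noise makes the rates strictly positive and does not change $\gamma$.

\section{Time-periodic behaviour in one dimension}\label{sec:one}
It suffices to prove Theorem~\ref{thm:one} for $2<\alpha<3$. Put $\beta=\alpha-2$ and fix an integer $J$ with $\min\{\beta,1-\beta\}J\geq500$. Constants may depend on $J$. No attempt is made to optimise exponents.

We use spins in $\{0,1\}$ and describe the dynamics in terms of \emph{registers}. A register with $2^m$ values occupies $2^m$ sites, indexed by $\mathbb{F}_2^m$. Its value is the sum of the indices of the sites with spin $1$. Any change of value is then a single spin flip. If fewer values are needed, the surplus ones are identified with one of the others. A counter modulo $2^m$ is stored on $m$ sites in a cyclic Gray code, so an increment is also a single flip.

We write $\rd(z)=\lfloor z+U\rfloor$ for unbiased random rounding, with a fresh uniform $U\in[0,1)$ each time. It is implemented by splitting a rate between two outcomes.

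Stage $k$ is a row of $M^J$ \emph{cells}, each an interval of $M^7$ sites. For $0\leq j\leq J$, the \emph{$j$-blocks} are the groups of $M^j$ consecutive cells in the $M$-adic partition of the stage. Let $h(x,y)$ be the least $j$ such that the cells $x,y$ lie in one $j$-block. All rates in stage $k$ carry a factor $\rho=\rho_k=M^{-21}$. We suppress this factor by measuring time in units of $1/\rho$, which we call \emph{slow time}, until real time is mentioned again.

\subsection{Fast channels}
Let $B$ be a $j$-block and $\ell_j=M^{\beta j+3}$. A \emph{channel} on $B$ consists of $2^j$ registers in each cell of $B$, called layers $1,\dots,2^j$. A register holds one of at most $M^4$ messages. In all layers but the last it may also be empty. The following transitions are driven by independent Poisson clocks.
\begin{enumerate}[(i)]
\item New messages are \emph{injected} into layer $1$ at cells of $B$, by clocks of total rate at least $1/\ell_j$.
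\item For $x,y\in B$ and $i<2^j$, at rate $M^{-\alpha h(x,y)}$, layer $i$ of $y$ is copied to layer $i+1$ of $x$, unless it is empty.
\item Each register outside the last layer is emptied at rate $1/\ell_j$.
\end{enumerate}
A cell \emph{displays} the message in its last layer. Given the initial configuration, the time and place at which this message was injected depend only on the clocks.

\begin{lemma}[Age of messages]\label{lem:channel}
Let $T_j=M^{\beta j+5}$, and let $I\subset[T_j,\infty)$ be an interval of length $M^{O(1)}$. W.o.p., for all $t\in I$, every cell of $B$ displays at time $t$ a message injected during $(t-T_j,t]$.
\end{lemma}

\begin{proof}
Cut time into windows of length $\ell_j$. Let $y,z$ lie in one $i$-block, $i\leq j$, and fix $2^i-1$ consecutive windows and $2^i$ consecutive layers. We claim that, with probability at least $(1-\e^{-1})^{2^i-1}$, there is a chain of copying events from $y$ to $z$ through these layers, with one event in each window.

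This is trivial for $i=0$. For $i\geq1$, the relevant clocks from the $(i-1)$-block of $y$ to that of $z$ have total rate at least
\begin{align*}
M^{2(i-1)-\alpha i}=M^{-\beta i-2}\geq1/\ell_j.
\end{align*}
Take the first of them that rings in the middle window, and apply the induction hypothesis to the earlier and to the later windows. This proves the claim.

Now fix $x\in B$ and $2^j$ consecutive windows. With probability at least $c>0$, depending only on $J$, there is an injection in the first window, a chain leads from there to the last layer of $x$, and no register on the chain is emptied during the two windows in which it is needed. In that case the display at $x$ is overwritten. Disjoint groups of windows are independent.

Hence, w.o.p., throughout the period concerned, every display is overwritten in each interval of length $2^{j+1}M\ell_j$, and every other register is emptied in each interval of length $M\ell_j$. Tracing a displayed message back through the layers bounds its age by $3\cdot2^jM\ell_j<T_j$.
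\end{proof}

\subsection{Reading the clock of a stage}
Put $P=M^4$ and $Q_j=M^{J-j}P$. Each cell $x$ has a counter $N_x$, which increases at rate $1$ and is stored modulo $Q_0$. In the analysis we regard $N_x$ as integer valued. Let $\bar N_B$ be the average of the counters in a block $B$.

We define recursively an estimate $X_x^j\in\R/Q_j\Z$ of $\bar N_B$, where $B$ is the $j$-block of $x$. It is a function of the registers in the cell $x$. We start with $X_x^0=N_x$.

Let $j<J$ and $A=(J-j)\log_2M$, so that $Q_j=2^AP$. For each ordered pair $B\neq B'$ of $j$-blocks in one $(j+1)$-block, and each $0\leq a\leq A$, we install a channel $(B,B',a)$ on $B$. Each pair $(y,y')\in B\times B'$ injects at $y$, at rate $M^{-\alpha(j+1)}$, the message
\begin{align*}
\rd\big(2^{-a}(X^j_{y'}-X^j_y)\big)\bmod P.
\end{align*}
The total injection rate is $M^{-\beta j-\alpha}\geq1/\ell_j$, as required. If $x\in B$ displays $z_0,\dots,z_A$ in these channels, put
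\begin{align}\label{eq:decode}
Y_{x,B'}=2^Az_A+\sum_{a<A}2^a[z_a-2z_{a+1}]\pmod{Q_j},
\end{align}
where $[\,\cdot\,]$ is the representative modulo $P$ in $[-P/2,P/2)$. If the $z_a$ are represented by integers with $\abs{z_a-2z_{a+1}}<P/2$, then the sum telescopes and $Y_{x,B'}\equiv z_0\pmod{Q_j}$. Finally, set
\begin{align*}
X_x^{j+1}=X_x^j+\frac1M\sum_{B'\neq B}Y_{x,B'}\pmod{Q_{j+1}}.
\end{align*}
We install one more channel, on the whole stage. At rate $1/\ell_J$, it injects $u_k$ at the last cell. The display at the first cell is $\hat u_k$. For large $k$, each cell contains a counter and at most $M^2$ registers of $2M^4$ sites, so everything fits.

We now return to real time. Let $\theta_k$ be $\rho^{-1}$ times the average of all counters in the stage, and put
\begin{align*}
R_k=M^{J-21},\qquad p_k=P/\rho=M^{25},\qquad W_k=M^{\beta J+27}.
\end{align*}
The configuration determines $\theta_k$ modulo $p_k$, and $\mathbf{(B1)}$ holds. Let $\mathscr{T}$ be the $\sigma$-algebra generated by all Poisson clocks of the system except those of the counters. It is independent of the counters and of the uniform variables used for rounding.

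\begin{lemma}[Reading errors]\label{lem:errors}
Let $I\subset[W_k,\infty)$ be an interval of length $M^{O(1)}$. On an event $G\in\mathscr{T}$ of overwhelming probability, one can define real random variables $e_x(t)$, $t\in I$, with the following properties.
\begin{enumerate}[(a)]
\item W.o.p., $X_x^J(t)/\rho\equiv\theta_k(t)+e_x(t)\pmod{p_k}$ and $\abs{e_x(t)}\leq CM^{24}$ for all $x$ and all $t\in I$.
\item The variable $e_x(t)$ is determined by $\mathscr{T}$ and the history up to time $t$. On $G$, it has conditional mean zero given $\mathscr{T}$ and the history up to time $t-W_k$, and $\E[e_x(t)^2|\mathscr{T}]\leq CM^{47}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in slow time, in which $W_k$ becomes $M^{\beta J+6}\geq\sum_{j\leq J}T_j$. Let $I_j$ be $I$ extended to the left by $\sum_{j\leq i<J}T_i$. Let $G$ be the event that the age bounds of Lemma~\ref{lem:channel} hold during $I_0$ for all channels of the stage.

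Write $D_{BB'}=\bar N_{B'}-\bar N_B$, which is a martingale. Put $E^0_x=0$. For $t\in I_{j+1}$ and $x$ in the $j$-block $B$, put
\begin{align}\label{eq:rec}
E_x^{j+1}(t)=E_x^j(t)+\frac1M\sum_{B'\neq B}\Big(E^j_{y'}(s)-E^j_y(s)+D_{BB'}(s)-D_{BB'}(t)+\xi\Big).
\end{align}
Here $s$, $(y,y')$ and $\xi$ are the time, the pair of cells and the rounding error of the injection whose message $x$ displays at time $t$ in the channel $(B,B',0)$. Define $e_x=E_x^J/\rho$.

For $j$-blocks, an increment of $D_{BB'}$ over a time at most $T_j$ has variance at most $2T_j/M^j\leq2M^5$. By Bernstein's maximal inequality, w.o.p.\ all such increments within $I_0$ are at most $M^3$ in absolute value. On this event, \eqref{eq:rec} gives $|E_x^j|\leq CM^3$ on $I_j$. We claim that also
\begin{align*}
X_x^j\equiv\bar N_B+E_x^j\pmod{Q_j}\qquad\text{on }I_j.
\end{align*}
Assume this for $j$. The message displayed at time $t\in I_{j+1}$ in the channel $(B,B',a)$ is then represented by the integer
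\begin{align*}
z_a=2^{-a}\big(D_{BB'}(s_a)+E^j_{y_a'}(s_a)-E^j_{y_a}(s_a)\big)+\xi_a,
\end{align*}
where $s_a,y_a,y_a',\xi_a$ describe its injection. This integer is within $CM^3$ of $2^{-a}D_{BB'}(t)$. Hence $\abs{z_a-2z_{a+1}}<P/2$, and \eqref{eq:decode} returns $z_0$. The average of the counters in the $(j+1)$-block is $\bar N_B+M^{-1}\sum_{B'\neq B}D_{BB'}$, so the claim follows for $j+1$. This proves (a).

Iterating \eqref{eq:rec} writes $E_x^J(t)$ as a linear combination of rounding errors and of increments of the martingales $D_{BB'}$. All of them belong to the period $(t-M^{\beta J+6},t]$. The coefficients and the times are $\mathscr{T}$-measurable, and the absolute values of the coefficients sum to at most $C$. Given $\mathscr{T}$ and the history before that period, each term is centred and has second moment at most $2M^5$. This proves (b).
\end{proof}

\subsection{The bridges}
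Bridge $k$ is a single cell of $M^{160}$ sites, with one register and one Poisson clock of rate $1/W_{k+1}$. When the clock rings, it takes the sample
\begin{align*}
\rd\big(X_y^J/\rho_{k+1}-X_x^J/\rho_k\big)\bmod p_k,
\end{align*}
where $x$ is the last cell of stage $k$ and $y$ is the first cell of stage $k+1$. This makes sense because $p_k$ divides $p_{k+1}$. We take $n_k=M^{54}$. To carry out \eqref{eq:update}, the register holds the number of samples taken so far, the first sample, the sum of the lifted differences from the first sample, and $u_k$. This needs at most $M^{54+25+79+1}$ values.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
\emph{Step 1: the periodic orbit.} Put $b_k=0$ and $\tau_k=n_kW_{k+1}=M^{\beta J+81+o(1)}$. Then $\tau_k/\tau_{k+1}\leq2^{-k}$, and $\tau_k/R_k\leq M^{-4}$ by the choice of $J$. Condition $\mathbf{(B2)}$ holds because a Poisson process modulo $n_k$ converges to the uniform law.

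We check $\mathbf{(B3)}$. W.o.p., the last batch completed before $t$ lies in $I=[t-3\tau_k,t]$, and no interval of length $2W_{k+1}$ contains more than $M$ of its sampling times $s_1,\dots,s_{n_k}$. These times are $\mathscr{T}$-measurable. By Lemma~\ref{lem:errors} for both stages, the $i$-th sample is w.o.p.\ represented by
\begin{align*}
\theta_{k+1}(s_i)-\theta_k(s_i)+e_i,\qquad\abs{e_i}\leq M^{24+o(1)},
\end{align*}
where $e_i$ includes the rounding error of the bridge. On a $\mathscr{T}$-measurable event of overwhelming probability, the $e_i$ are conditionally centred with second moments at most $M^{48}$, and they are conditionally uncorrelated if their times differ by more than $W_{k+1}$. Their average thus has conditional second moment at most $M^{49}/n_k=M^{-5}$.

By Chebyshev's and Doob's inequalities, outside an event of probability $O(M^{-2})$, this average is at most $M^{-1}$ in absolute value, and $\theta_{k+1}-\theta_k$ stays within $M^{-1}$ of its value at $t$ throughout $I$. In particular, the representatives have diameter less than $p_k/2$. By Lemma~\ref{lem:channel}, the value $\hat u_{k+1}$ used in \eqref{eq:update} is w.o.p.\ equal to $u_{k+1}(t')$ for some $t'\in[t-4\tau_k,t]$. So $\mathbf{(B3)}$ holds, and Proposition~\ref{prop:relay} applies.

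\emph{Step 2: the decay condition.} Each Poisson clock defines a rule that changes one register or counter and consults at most three cells, including its own. For sites $v\neq v'$, let $r(v,v')$ be the total rate of the rules that can flip $v$ and consult the cell of $v'$. Then $\gamma(v,v')\leq Cr(v,v')$.

First consider rules inside stage $k$. If $v,v'$ lie in different cells $x,y$, these rules contribute at most $\rho M^{-\alpha h(x,y)}$, while $\abs{v-v'}\leq M^{7+h(x,y)}$. If $v,v'$ lie in the same cell, they contribute at most $C\rho$, because $\sum_yM^{-\alpha h(x,y)}\leq2$, while $\abs{v-v'}\leq M^7$. The two rules that involve bridge $k$ have rate at most $M^{-\beta J}\leq M^{-500}$ and range at most $2M^{160}$. As $\rho M^{7\alpha}\leq1$, we obtain
\begin{align}\label{eq:r}
r(v,v')\leq C\abs{v-v'}^{-\alpha}.
\end{align}
The rates are therefore bounded and continuous and satisfy $\mathbf{(D_\alpha)}$. Adding the noise from Proposition~\ref{prop:relay} gives the strictly positive version.

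\emph{Step 3: translation invariance.} Add to each spin a frozen coordinate with the four values $0$, $1$, $\langle$ and $\rangle$. Give each cell a different \emph{label}: a word of the same length as the cell, which starts with $\langle$, ends with $\rangle$ and is binary in between. Apply each rule at every translate at which the labels of all the cells it consults appear in their correct relative positions. The resulting rates are translation invariant.

Two occurrences of labels cannot overlap. So in any configuration, the active rules that can flip $v$ all come from one translate of one cell. Hence the rates remain bounded, and \eqref{eq:r} holds for the active rules in each configuration. In particular, the rules reaching beyond distance $R$ have total rate $O(R^{1-\alpha})$, which gives continuity. Changing the spin at $v'$ only affects rules that consult $v'$ and are active before or after the change. So $\mathbf{(D_\alpha)}$ still holds. If each label is written on its own cell and $0$ is written elsewhere, we recover the original system and its periodic orbit.
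\end{proof}

\section{Time-periodic behaviour in two dimensions}\label{sec:two}
\subsection{Processors}
Let $m=m_k$ be the least power of two that is at least $k^{c_*}$, where $c_*\geq1$ is a constant, and let $K=m^4$. A \emph{processor} of index $k$ lives in a square tile of side $m^2$. It has two buffers of $O(k^2)$ bits and a pointer bit. Its \emph{word} is the content of the buffer indicated by the pointer. It makes steps at the times of its own Poisson clock of rate $1$, and it repeats the following loop of exactly $K$ steps.
\begin{enumerate}[(i)]
\item Idle for at least $K/2$ steps.
\item For each adjacent processor, read its pointer and then both of its buffers, and keep the indicated one.
\item Compute a new word from the current word and the words just read. Write it into the buffer that is not indicated.
\item In the last step, \emph{publish} the new word by flipping the pointer.
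\end{enumerate}
Parts (ii)--(iv) take $O(m^3)$ steps, and the position of each operation in the loop does not depend on the data. Each processor will have at most four adjacent ones, whose indices differ from its own by at most one. The computations will be additions, comparisons and shifts of numbers with $O(k^2)$ bits. We choose $c_*$ so that (ii)--(iv) can be done by a Boolean circuit with at most $m$ binary gates and bounded fan-out.

\begin{lemma}[Realisation]\label{lem:proc}
Such an arrangement of processors can be realised by a nearest-neighbour system on $\Z^2$ with single-site updates, a finite local state space and finitely many different local rules. From any initial configuration, each processor works as described after an almost surely finite stopping time.
\end{lemma}

\begin{proof}
Place the $O(m)$ data bits of a processor, including one for each gate, at distinct sites on the diagonal of its tile, with the pointer in a corner. A head carrying two bits evaluates the gates in order, by visiting the two inputs and then the output. Bits of the indicated buffer are overwritten with their old values.

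Between visits, the head follows a horizontal and then a vertical segment. The resulting tour starts and ends at the pointer and has length $O(m^3)$. Each data bit is visited a bounded number of times, and each row or column contains at most one data bit of each tile. So every site is traversed a bounded number of times by all tours together. To reach the length $K$, let the head first walk out and back along a self-avoiding path in its tile, pausing once if parity requires it. We obtain a cyclic list of $K$ \emph{slots}, with consecutive slots at equal or neighbouring sites, and with a bounded number of slots at each site.

Each slot $i\in\Z/K\Z$ holds two carried bits and a control bit $\chi_i$. Slot $i\neq0$ is enabled if $\chi_i\neq\chi_{i-1}$, and slot $0$ is enabled if $\chi_0=\chi_{-1}$. An enabled slot fires at rate $1$. It then flips $\chi_i$, copies the carried bits of slot $i-1$, and applies a prescribed Boolean operation to these and to the data bit at its own site. This is a single-site nearest-neighbour update, and only finitely many types of site occur.

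The number of enabled slots is odd. They move forward and annihilate in pairs when they meet, so eventually exactly one remains. From the start of its next loop, the processor works as described.
\end{proof}

A read returns the word that was current when the pointer was read, unless the processor being read makes half a loop while the reader makes $O(m^3)$ steps. This has probability at most $\e^{-cK}$, which is negligible since $K\geq k^4$. So w.o.p.\ all reads by $M^{O(1)}$ processors during a period of length $M^{O(1)}$ are correct.

\subsection{Stages and bridges}
Stage $k$ is an $\ell\times\ell$ array of processors of index $k$, where $\ell=\ell_k=M^{20}$. Bridge $k$ is a single processor of index $k$. Stages and bridges stand next to each other on the horizontal axis. Thus bridge $k$ is adjacent to the lower right processor of stage $k$ and the lower left processor of stage $k+1$.

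The word of a processor $x$ in stage $k$ contains a multiple of $K$ modulo $\ell^3$, which increases by $K$ in each loop. Adding the position of the head gives a step counter $\Pi_x$ modulo $\ell^3$, which we regard as integer valued. Put
\begin{align*}
\theta_k=\ell^{-2}\sum_{x\text{ in stage }k}\Pi_x,\qquad R_k=\ell^2=M^{40},\qquad p_k=\ell.
\end{align*}
Then $\mathbf{(B1)}$ holds.

The word also contains partial sums modulo $\ell^3$. In each loop, a processor sets its \emph{column sum} to its own counter at the coming publication plus the column sum read from above. A processor in the bottom row also sets its \emph{leftward sum} to its new column sum plus the leftward sum read from its right neighbour. It updates a \emph{rightward sum} symmetrically. Summands from outside the stage are zero. The bottom row also passes $u_k$ from bridge $k$ to the left, by copying. The copy in the lower left corner is $\hat u_k$.

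Bridge $k$ takes a sample in every $(M^{12}/K)$-th loop. The sample is
\begin{align*}
\ell_{k+1}^{-2}\cdot(\text{leftward sum of stage }k+1)-\ell_k^{-2}\cdot(\text{rightward sum of stage }k)\pmod{p_k},
\end{align*}
with both sums read from the adjacent corners. We take $n_k=M^{24}$ and $\tau_k=M^{36}$. A batch lasts $\tau_k$ steps, so $\mathbf{(B2)}$ holds as in Section~\ref{sec:one}.

\subsection{The error of a sample}
Let $\mathbb{V}$ be the set of processors in stages $k$ and $k+1$. The sums travel along a tree on $\mathbb{V}$ rooted at bridge $k$, of depth at most $2\ell_{k+1}$. Put $a_x=-\ell_k^{-2}$ in stage $k$ and $a_x=\ell_{k+1}^{-2}$ in stage $k+1$. Then
\begin{align*}
\sum_xa_x=0,\qquad\sum_x\abs{a_x}=2,\qquad\sum_xa_x\Pi_x=\theta_{k+1}-\theta_k.
\end{align*}
Let $K_x$ be the loop length of $x$. The head positions $\Pi_x\bmod K_x$ are independent Poisson walks on cycles. After time $u$, such a walk is within
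\begin{align}\label{eq:mix}
K_x\exp(-cu/K_x^2)
\end{align}
of the uniform law in total variation, as one sees from its Fourier coefficients. Since $\mathbf{(B3)}$ only concerns large times, we may assume that the head positions in $\mathbb{V}$ are stationary and defined for all real times.

Consider a sampling loop of the bridge that starts at a stopping time $s$ of the bridge's clock. Let $\mathbf{y}$ be the vector of its $K$ waiting times. We define times $r_x$ and $t_x$ recursively along the tree.
\begin{itemize}
\item For a child $x$ of the bridge, $r_x$ is the time at which the bridge reads the pointer of $x$ in this loop.
\item For any $x$, $t_x$ is the last publication time of $x$ before $r_x$.
\item For a child $y$ of $x$, $r_y$ is the time at which $x$ read the pointer of $y$ in the loop ending at $t_x$.
\end{itemize}
If all reads are correct, the sample is represented by $\sum_xa_x\Pi_x(t_x)$.

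The time $r_x$ is determined by the clocks of the ancestors of $x$. By stationarity, $r_x-r_y$ is therefore independent of these clocks and has a fixed law. It is dominated by a sum of $2K_x$ standard exponential variables. So $s-r_x$ is a sum of at most $M^{20+o(1)}$ independent terms, each with sub-exponential norm $M^{o(1)}$.

Put $d_x=\E[s-r_x]$ and $w=M^{11}$. These are deterministic, and $\abs{d_x}\leq M^{21}$. Let $G$ be the event that, for every $x\in\mathbb{V}$, the window
\begin{align*}
I_x=[s-d_x-w,\ s-d_x+w]
\end{align*}
contains $r_x$ and the last $2K_x$ steps of $x$ before $r_x$, and contains at most $3w$ steps of $x$ in total. By Bernstein's inequality, $G$ holds w.o.p. Define
\begin{align*}
\varepsilon=\mathbf{1}_G\sum_{x\in\mathbb{V}}a_x\big(\Pi_x(t_x)-\Pi_x(s-d_x)\big).
\end{align*}
Then $\abs{\varepsilon}\leq6w$. Working outwards from the root, one can decide whether $G$ holds, and compute $\varepsilon$, from $\mathbf{y}$ and the paths $(\Pi_x(s-d_x+v)\bmod K_x)_{\abs{v}\leq w}$, $x\in\mathbb{V}$. So $\varepsilon$ is a fixed function of these data. Its conditional mean given the bridge's clock is a fixed function $g(\mathbf{y})$. Put $\bar g=\E g(\mathbf{y})$.

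\begin{lemma}[Averaging a batch]\label{lem:batch}
Let $\varepsilon_1,\dots,\varepsilon_{n_k}$ be the above variables for the samples of a batch that starts at a stopping time of the bridge's clock. Then
\begin{align*}
\E\Big[\Big(\frac1{n_k}\sum_i\varepsilon_i-\bar g\Big)^2\Big]\leq CM^{-2}.
\end{align*}
\end{lemma}

\begin{proof}
The vectors $\mathbf{y}_i$ are independent and identically distributed. W.o.p., the starting times of the sampling loops are at least $M^{12}/2$ apart. Condition on the bridge's clock and assume this. For $i\neq i'$, the two windows of each processor are then at least $M^{12}/4$ apart. By \eqref{eq:mix} and a union bound over $\mathbb{V}$, the two families of paths are independent up to a negligible error in total variation. Up to negligible errors, we get
\begin{align*}
\E[\varepsilon_i\varepsilon_{i'}]=\E[g(\mathbf{y}_i)g(\mathbf{y}_{i'})]=\bar g^2.
\end{align*}
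The diagonal terms contribute at most $36w^2/n_k=36M^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $d=2$. We verify $\mathbf{(B3)}$ with $b_k=\bar g-\sum_xa_xd_x$. W.o.p., the last batch completed before $t$ is one of the first four batches that start after time $t-3\tau_k$, and these four lie within distance $3\tau_k$ of $t$. Each of them starts at a stopping time, so it suffices to treat one of them and use a union bound.

Let $s_i$ be the start of its $i$-th sampling loop. W.o.p., the $i$-th sample is represented by
\begin{align*}
\theta_{k+1}(t)-\theta_k(t)+\varepsilon_i+\sum_xa_x\big(\Pi_x(s_i-d_x)-\Pi_x(t)\big).
\end{align*}
Given the bridge's clock, the last sum is a weighted sum of independent Poisson variables, with weights at most $\ell^{-2}$ in absolute value. Because $\sum_xa_x=0$, its mean is $-\sum_xa_xd_x$. Its variance is at most $C\tau_k/\ell^2=CM^{-4}$. By Bernstein's inequality, w.o.p.\ it is within $M^{-1}$ of its mean for all $i$.

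The representatives thus have diameter at most $12w+2<p_k/2$. By Lemma~\ref{lem:batch} and Chebyshev's inequality, outside an event of probability $O(M^{-1})$, their average is within $2M^{-1/2}$ of $\theta_{k+1}(t)-\theta_k(t)+b_k$. Finally, $\hat u_{k+1}$ has passed through $\ell_{k+1}$ processors, so w.o.p.\ it is a value that $u_{k+1}$ had at most $M^{21}$ time units earlier. This proves $\mathbf{(B3)}$.

Proposition~\ref{prop:relay} now gives a periodic orbit, also for a strictly positive version of the rates. For the translation-invariant version, store the type of each site from Lemma~\ref{lem:proc} in a frozen coordinate. For $d\geq3$, run independent copies in parallel planes and take the product of the periodic laws.
\end{proof}

\section{Outlook}\label{sec:outlook}
For the class of systems studied in \cite{JK26}, the results above determine the dimensions and power laws for which time-translation symmetry can be broken. They leave some narrower classes open.

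Our periodic systems are translation invariant or locally irreducible, but not both, and their periodic laws are not translation invariant. In particular, we do not decide whether a finite-range system on $\Z^2$ with \emph{uniformly} positive rates can oscillate. The arguments in the physics literature concern generic noisy systems and are not contradicted by Theorem~\ref{thm:two}. Extending our construction to that class would require processors that work reliably under noise of fixed strength.

We also do not know whether the rates of convergence in Theorem~\ref{thm:quant} are optimal.

\begin{thebibliography}{GMSB93}
\bibitem[Bis04]{Bis04} M.~Biskup. On the scaling of the chemical distance in long-range percolation models. \emph{Ann. Probab.} 32, 2004.
\bibitem[CD16]{CD16} S.~Chatterjee and P.~S. Dey. Multiple phase transitions in long-range first-passage percolation on square lattices. \emph{Comm. Pure Appl. Math.} 69, 2016.
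\bibitem[GMSB93]{GMSB93} G.~Grinstein, D.~Mukamel, R.~Seidin and C.~H. Bennett. Temporally periodic phases and kinetic roughening. \emph{Phys. Rev. Lett.} 70, 1993.
\bibitem[Her90]{Her90} T.~Herman. Probabilistic self-stabilization. \emph{Inform. Process. Lett.} 35, 1990.
\bibitem[HS77]{HS77} R.~A. Holley and D.~W. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55, 1977.
\bibitem[JK14]{JK14} B.~Jahnel and C.~K\"ulske. A class of nonergodic interacting particle systems with unique invariant measure. \emph{Ann. Appl. Probab.} 24, 2014.
\bibitem[JK25a]{JK25a} B.~Jahnel and J.~K\"oppl. Time-periodic behaviour in one- and two-dimensional interacting particle systems. arXiv:2402.12300.
\bibitem[JK25b]{JK25b} B.~Jahnel and J.~K\"oppl. On the long-time behaviour of reversible interacting particle systems in one and two dimensions. \emph{Probab. Math. Phys.}, 2025.
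\bibitem[JK26]{JK26} B.~Jahnel and J.~K\"oppl. Restriction and mixing properties of interacting particle systems with unbounded range. arXiv:2603.21817, 2026.
\bibitem[Kit95]{Kit95} A.~Yu. Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.
\bibitem[Lac23]{Lac23} D.~Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4, 2023.
\bibitem[LYZ24]{LYZ24} D.~Lacker, L.~C. Yeung and F.~Zhou. Quantitative propagation of chaos for non-exchangeable diffusions via first-passage percolation. arXiv:2409.08882, 2024.
\bibitem[Lig05]{Lig05} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 2005.
\bibitem[Mou95]{Mou95} T.~S. Mountford. A coupling of infinite particle systems. \emph{J. Math. Kyoto Univ.} 35, 1995.
\bibitem[RV96]{RV96} A.~F. Ram\'irez and S.~R.~S. Varadhan. Relative entropy and mixing properties of interacting particle systems. \emph{J. Math. Kyoto Univ.} 36, 1996.
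\end{thebibliography}

\end{document}
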